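\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,bm}
\usepackage{enumitem}

\newcommand{\real}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\ind}{{\bm 1}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\def\tr{{\rm tr}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}{Remark}

\begin{document}

\title{The Sampled-Leverage Framework: Optimal Spectral Sparsifiers under Vertex and Edge Faults}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Spectral sparsifiers replace a graph by a small number of reweighted edges, but the failure of a single vertex can destroy the approximation. We determine how many edges are needed to prevent this. Every weighted graph $G$ on $n$ vertices has a reweighted subgraph $H$ with $O(fn/\eps+n/\eps^2)$ edges such that $H-F$ is a $(1\pm\eps)$-spectral approximation of $G-F$, simultaneously for all sets $F$ of at most $f$ vertices and edges. This size is optimal up to a constant factor whenever it is below $n^2$. In particular, $1/\eps$ faults can be tolerated within the size of an ordinary sparsifier. The proof averages electrical flows over random induced subgraphs. This produces one matrix with small diagonal that controls all fault sets, and a Kadison--Singer signing of that matrix replaces the union bound over faults. The optimal size is attained in randomized polynomial time, and size $O(fn/\eps+n\log n/\eps^2)$ in nearly linear time. We also obtain optimal bounds for the deletion of rows, and of groups of rows, from a matrix.

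\noindent \textbf{Key words:} fault tolerance; Kadison--Singer problem; leverage score; random partition; spectral sparsification; vertex failure.
\end{abstract}

\clearpage

\section{Introduction}\label{sec.intro}

Graph sparsification is a basic tool for computing with large networks. A cut sparsifier (Bencz\'ur and Karger, 1996) preserves every cut of a graph $G$, and a spectral sparsifier (Spielman and Teng, 2011) preserves the whole Laplacian quadratic form, up to a factor $1\pm\eps$. Sampling by effective resistances gives $O(n\log n/\eps^2)$ edges (Spielman and Srivastava, 2011), and the optimal size is $O(n/\eps^2)$ (Batson et al., 2012). These guarantees concern the intact graph. In many networks, however, vertices and edges fail after the sparsifier has been built. One then needs a reweighted subgraph $H$ such that
\begin{equation}\label{eq.goal}
(1-\eps)L_{G-F}\preceq L_{H-F}\preceq(1+\eps)L_{G-F}\quad\mbox{for all $F$ with $|F|\le f$},
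\end{equation}
where $L$ denotes the Laplacian and $F$ is a set of failed vertices and edges. The analogous questions for connectivity and distances are well understood. Connectivity under $f$ faults is preserved by $O(fn)$ edges (Nagamochi and Ibaraki, 1992). For distances, work of Chechik et al.\ (2010) and Dinitz and Krauthgamer (2011) led to the optimal vertex fault-tolerant spanners of Bodwin and Patel (2019).

Much less is known about (\ref{eq.goal}). Zhu et al.\ (2019) introduced fault-tolerant cut and spectral sparsifiers, and combined fault-tolerant spanners with sampling to obtain $n(f+\eps^{-2})\,{\rm polylog}(n)$ edges. Oko et al.\ (2022, Section~7.8.2), who extend this method to hypergraphs, call its type of guarantee \emph{weak}. It holds with high probability for a fault set fixed in advance, and they contrast it with the guarantee for spanners, which covers all fault sets at once. A union bound over the $n^{O(f)}$ fault sets would cost a factor $f\log n$ in the term $n/\eps^2$. To our knowledge, the optimal size under (\ref{eq.goal}) has remained open for every $f\ge1$, for cuts as well as for quadratic forms.

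This paper shows that the optimal size is
\[
\Theta\left(\min\left\{n^2,\ \frac{fn}{\eps}+\frac{n}{\eps^2}\right\}\right).
\]
The result contains the theorem of Batson et al.\ as the case $f=0$. For constant $\eps$, it says that all cuts, flow values and effective resistances of all the graphs $G-F$ can be approximated with the $O(fn)$ edges that are already needed for connectivity. The upper bound rests on the \emph{sampled leverage} of an edge, which is its expected leverage score in a random induced subgraph containing it. We prove that the edges of small sampled leverage can be split into two halves that have almost the same energy in every $G-F$.

Our result differs from related work in three respects. First, a failed vertex may remove up to $n-1$ edges. Recent robust coresets instead deal with a bounded number of individual terms. In et al.\ (2025) preserve a trimmed loss, and Prabhu et al.\ (2026) recover the original loss after $f$ stored entries are corrupted, with an overhead proportional to $f/\eps$. Neither guarantee implies (\ref{eq.goal}). Second, our bound has no logarithmic factor, and the costs of faults and of accuracy are added rather than multiplied. Third, the guarantee is uniform in $F$, which provably costs more than the weak guarantee. Several ingredients are borrowed. Vertex sampling as a means of avoiding faults is used by Dinitz and Krauthgamer (2011), and at rate about $1/f$ by Assadi and Shah (2023). Our count of high-leverage edges follows the uniform sampling argument of Cohen et al.\ (2015). The signing comes from the solution of the Kadison--Singer problem (Marcus et al., 2015), and repeated halving is a standard route from signings to sparsifiers (see Reis and Rothvoss, 2020). The new ingredient is Theorem~\ref{thm.envelope}, which reduces all fault sets to one signing problem.

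The paper makes three contributions:
\begin{itemize}
\item[(i)] We prove matching upper and lower bounds for spectral sparsifiers under vertex and edge faults. The term $fn/\eps$ is shown to be necessary even for arbitrary data structures.
\item[(ii)] We attain the optimal size in polynomial time. A nearly linear-time algorithm, based on random vertex partitions, loses a factor $\log n$ in the second term only.
\item[(iii)] We treat general matrices with $d$ columns, for which $f$ failed rows cost $fd/\eps+d/\eps^2$ and $f$ failed groups of rows cost $fd/\eps^2$.
\end{itemize}

Section~\ref{sec.framework} defines sampled leverage and states the structural theorem. Section~\ref{sec.tolerance} derives the optimal size and the algorithms, Section~\ref{sec.insights} compares fault models, and Section~\ref{sec.conclusion} discusses what remains open. The proofs are given in the Appendix.

\section{The Sampled-Leverage Framework}\label{sec.framework}

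We treat graphs and matrices together. Let $V$ be a finite set, let $E$ be a family of $m$ distinct $r$-element subsets of $V$, called \emph{terms}, and let $b_e\in\real^d$ be a vector for each $e\in E$. Two cases are considered.
\begin{itemize}
\item \emph{Graphs} ($r=2$). Here $(V,E)$ is a simple graph with $n$ vertices and positive weights $w_e$. We take $d=n$ and $b_e=\sqrt{w_e}(\ind_u-\ind_v)$ for $e=\{u,v\}$.
\item \emph{Matrices} ($r=1$). Here $V$ indexes the rows of a matrix with $d$ columns, $E$ consists of the singletons, and the $b_e$ are the rows.
\end{itemize}
A \emph{fault set} is a set $F\subseteq V\cup E$. A term \emph{fails} if it belongs to $F$ or contains an element of $F\cap V$. Otherwise it \emph{survives}. For $z\in\real^d$, define $\phi=\phi(F,z)\in\real^E$ and $Q=Q(F,z)$ by
\begin{equation}\label{eq.phi}
\phi_e=\ind\{e\mbox{ survives}\}\,b_e^\top z,\qquad Q=\|\phi\|^2.
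\end{equation}
Nonnegative multipliers $(s_e)_{e\in E}$ form an \emph{$(f,\eps)$-sparsifier} if
\[
\Big|\sum_{e\in E}s_e\phi_e^2-Q\Big|\le\eps Q\quad\mbox{for all $z$ and all $F$ with $|F|\le f$}.
\]
Its \emph{size} is the number of nonzero $s_e$. For graphs we have $Q=z^\top L_{G-F}z$, so this is (\ref{eq.goal}). Throughout, $f\ge0$ is an integer, $0<\eps\le1/2$, and all implied constants are absolute.

For $W\subseteq V$, let $\Pi_W$ be the orthogonal projection of $\real^E$ onto the subspace
\[
\Big\{\big(\ind\{e\subseteq W\}\,b_e^\top z\big)_{e\in E}:z\in\real^d\Big\}.
\]
For an edge $e\subseteq W$ of a graph, $\Pi_W(e,e)$ is $w_e$ times the effective resistance of $e$ in the induced subgraph $G[W]$. Let $U\subseteq V$ contain each element independently with probability $p$. The \emph{sampled leverage} of $e$ at rate $p$ is
\begin{equation}\label{eq.ell}
\ell_e=\Ex\,\Pi_{U\cup e}(e,e)\in[0,1].
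\end{equation}
Only few terms can have large sampled leverage.

\begin{lem}[Total sampled leverage]\label{lem.total}
For graphs and for matrices, $\sum_{e\in E}\ell_e\le d/p$.
\end{lem}

The remaining terms have a common structure, which the next theorem describes.

\begin{thm}[A common envelope for all fault sets]\label{thm.envelope}
Assume $0<p\le1/8$ and $fp\le1/8$, and let $E'$ be any set of terms with $\ell_e\le1/2$. There is a symmetric matrix $N$, indexed by $E'$, with
\[
0\preceq N\preceq I\qquad\mbox{and}\qquad N_{ee}\le2p\quad(e\in E'),
\]
that has the following property. For every $z$ and every $F$ with $|F|\le f$, there is a vector $\psi\in\real^{E'}$ such that
\begin{enumerate}[label=(\alph*)]
\item $\psi\psi^\top\preceq5QN$;
\item $\psi_e=\kappa_e\phi_e$ with $1-4fp\le\kappa_e\le1$ for every surviving $e\in E'$;
\item the sum of $\psi_e^2$ over the failed $e\in E'$ is at most $4fpQ$.
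\end{enumerate}
\end{thm}

The essential feature of Theorem~\ref{thm.envelope} is that $N$ does not depend on $F$. This has two consequences:
\begin{itemize}
\item Every vector $\phi(F,z)$, restricted to $E'$, is close to a point of one fixed ellipsoid, scaled by $\sqrt{Q}$. A signing that balances this ellipsoid therefore works for all fault sets.
\item A failed vertex contributes at most $4pQ$ to (c), whatever its degree and the weights of its edges. It costs no more than a failed edge.
\end{itemize}

\begin{rmk}\label{rmk.flow}
For graphs, $\psi_e$ is obtained by recovering the potential difference across $e$ from an electrical flow through a random set $U$ that avoids the faults, and then averaging over $U$. Every edge of $G[U\cup e]$ other than $e$ has an endpoint in $U$, so it is present with probability at most $p$. This is the source of the bound on $N_{ee}$.
\end{rmk}

\section{The Fault Tolerance of Sampled-Leverage Halving}\label{sec.tolerance}

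We first turn Theorem~\ref{thm.envelope} into a step that removes a constant fraction of the terms. Repeating this step gives the optimal size.

\subsection{Error analysis of one halving step}\label{sec.halving}

Given signs $x_e\in\{-1,1\}$ for $e\in E'$, the \emph{halving step} uses the multipliers $s_e=1+x_e$ on $E'$ and $s_e=1$ elsewhere. It deletes the terms with sign $-1$ and doubles those with sign $+1$.

\begin{cor}[Error of a halving step]\label{cor.halving}
In the setting of Theorem~\ref{thm.envelope}, let $R$ be a matrix with columns $(v_e)_{e\in E'}$ such that $R^\top R\succeq N$. For any signs, the halving step is an $(f,\,5\sigma+12fp)$-sparsifier, where
\[
\sigma=\Big\|\sum_{e\in E'}x_ev_ev_e^\top\Big\|.
\]
For $R=N^{1/2}$, there are signs with $\sigma\le4\sqrt{2p}$.
\end{cor}

The error separates into a discrepancy term of order $\sqrt p$, which does not involve $f$, and a fault term of order $fp$. The two terms in the size bound below come from these two errors.

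\subsection{The optimal size of fault-tolerant sparsifiers}\label{sec.optimal}

\begin{thm}[Upper bound]\label{thm.upper}
Every weighted graph on $n$ vertices has an $(f,\eps)$-sparsifier with $O(fn/\eps+n/\eps^2)$ edges. Every matrix with $d$ columns has an $(f,\eps)$-sparsifier with $O(fd/\eps+d/\eps^2)$ rows. The nonzero multipliers can be taken to be powers of two.
\end{thm}

\begin{rmk}\label{rmk.rewire}
Suppose that the failed vertices return with arbitrary new edges of nonnegative weight, and that these edges are added to both $G-F$ and $H-F$. The same positive semidefinite matrix is then added to both Laplacians, and (\ref{eq.goal}) persists. Thus $H$ also tolerates an arbitrary rewiring of $f$ vertices.
\end{rmk}

\begin{thm}[Lower bounds]\label{thm.lower}
Let $n\ge2$.
\begin{enumerate}
\item Every $(f,\eps)$-sparsifier of the complete graph $K_n$ has minimum degree $\Omega(\min\{n,\ f/\eps+1/\eps^2\})$. This holds even if only vertices, or only edges, may fail.
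\item Let $f\ge1$, $\eps\le1/4$ and $k=\lfloor f/(2\eps)\rfloor\le n/32$. Consider any encoding of unweighted $n$-vertex graphs from which every degree in $G-F$ can be recovered within a factor $1\pm\eps$, for every set $F$ of at most $f$ vertices. Such an encoding uses $\Omega(nk\log(n/k))$ bits in the worst case.
\end{enumerate}
\end{thm}

Applied to the incidence matrix of $K_d$, part~1 shows that the bound for matrices is also optimal whenever it is below $d^2$. Part~2 uses only degrees, so it applies to any data structure for cuts. For unweighted graphs, the sparsifier of Theorem~\ref{thm.upper} takes $O(\log n)$ bits per edge. It is therefore optimal among all such data structures when $f\ge1/\eps\ge4$ and $f/\eps\le n^{0.99}$. The two theorems are summarized below.\\

\hrule
\vspace{0.25cm}
\centerline{\bf Optimal Size under Adversarial Faults}
\vspace{0.25cm}
\hrule
\begin{enumerate}[label=(\Alph*)]
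\item For $f\le1/\eps$, an $(f,\eps)$-sparsifier needs no more than the $O(n/\eps^2)$ edges of an ordinary spectral sparsifier.
\item For $f>1/\eps$, the worst-case size is $\Theta(\min\{n^2,fn/\eps\})$, for vertex faults and for edge faults alike.
\end{enumerate}
\hrule
\vspace{0.7cm}

The construction is the following loop. It has a target size $M$, and $m$ denotes the current number of terms.\\

\hrule
\vspace{0.25cm}
\centerline{\bf Implementation Algorithm for Sampled-Leverage Halving}
\vspace{0.25cm}
\hrule
\vspace{0.25cm}
\noindent While $m>M$, apply these steps to the current weighted terms.
\begin{enumerate}
\item Put $q=\lfloor m/(8d)\rfloor$ and $p=2/q$. Estimate every $\ell_e$ within $1/8$, and let $E'$ consist of the terms whose estimate is at most $1/4$. Stop with failure if $|E'|<m/2$.
\item Choose signs on $E'$ by one of two rules. The \emph{balanced rule} takes signs with $\sigma\le8\sqrt p$ in Corollary~\ref{cor.halving}. The \emph{random rule} takes independent uniform signs.
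\item Reverse all signs if fewer than half of them are $-1$, and perform the halving step.
\end{enumerate}
\hrule
\vspace{3ex}

\noindent For graphs, Step~1 can be carried out by partitioning the vertices at random into $q$ classes and computing leverage scores within each union of two classes. With the random rule, the matrix $N$ appears only in the analysis. Below, ``with high probability'' means with probability at least $1-1/m$, where $m$ is the number of input terms.

\begin{thm}[Running time]\label{thm.time}
The following hold for a sufficiently large constant $C$.
\begin{enumerate}
\item For rational input, the balanced rule with $M=Cd(f/\eps+1/\eps^2)$ can be implemented in polynomial time, and it returns an $(f,\eps)$-sparsifier with high probability.
\item For graphs whose weight ratios are polynomially bounded, the random rule with $M=Cn(f/\eps+\log n/\eps^2)$ runs in expected time $O(m\,{\rm polylog}\,n)$, and it returns an $(f,\eps)$-sparsifier with high probability.
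\end{enumerate}
\end{thm}

\subsection{Determination of the sampling rate $\bm p$}\label{sec.rate}

The rate $p$ balances progress against accuracy. By Lemma~\ref{lem.total}, at most $8d/p$ terms have $\ell_e>1/8$, so $p$ must be of order at least $d/m$ for the count to guarantee progress. The error in Corollary~\ref{cor.halving} increases with $p$, which makes the smallest such order the best choice. Step~1 gives
\begin{equation}\label{eq.p}
16d/m\le p\le32d/m
\end{equation}
whenever $m\ge8d$, and a round with the balanced rule has error $O(\sqrt{d/m}+fd/m)$. These errors grow geometrically as $m$ decreases, so the last round determines the total. The rate does not depend on $f$ or $\eps$, which enter the algorithm only through $M$.

\section{Insights into the Cost of Fault Tolerance}\label{sec.insights}

\subsection{Comparison of adversarial and oblivious faults}\label{sec.oblivious}

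Faults are \emph{oblivious} if $F$ is chosen without seeing the sparsifier. This is the setting of the weak guarantee, and here the random rule can be run for longer.

\begin{thm}[Oblivious faults]\label{thm.oblivious}
In part~2 of Theorem~\ref{thm.time}, take $M=Cn(f+\log n/\eps^2)$ instead. The running time is unchanged. For each fixed $F$ with $|F|\le f$, the output $H$ satisfies $(1-\eps)L_{G-F}\preceq L_{H-F}\preceq(1+\eps)L_{G-F}$ with high probability.
\end{thm}

Two observations follow.
\begin{itemize}
\item Compared with Zhu et al.\ (2019), the term $fn$ no longer carries a logarithmic factor. This term is necessary for $f<n/2$. In $K_{f+1,\,n-f-1}$, each edge becomes a bridge after a suitable set of $f$ vertices fails, so each edge must be kept with high probability.
\item The two models differ by a polynomial factor. For $f=\eps^{-2}=\sqrt n$, oblivious faults require $O(n^{3/2}\log n)$ edges, whereas adversarial faults require $\Theta(n^{7/4})$.
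\end{itemize}

\subsection{Comparison of vertex faults and color faults}\label{sec.color}

In the color model of Petruschka et al.\ (2024), the edges are divided into classes of arbitrary size, and a fault removes a whole class. For matrices, a class may consist of the observations supplied by one site. A color fault resembles a vertex fault in removing many terms at once, but its price is higher.

\begin{thm}[Color faults]\label{thm.color}
Let $f\ge1$, and color the rows of a matrix with $d$ columns arbitrarily. There are nonnegative multipliers, $O(fd/\eps^2)$ of them nonzero, that preserve the quadratic form of the surviving rows within a factor $1\pm\eps$ after any set of at most $f$ colors is deleted. If $\eps^{-2}\le d$, then $\Omega(fd/\eps^2)$ rows are necessary in the worst case.
\end{thm}

With $d=n$, the theorem covers edge-colored multigraphs. The gap between $fn/\eps^2$ and $fn/\eps+n/\eps^2$ is explained by Remark~\ref{rmk.flow}. Adding a color to $U$ brings in all of its rows at once. Adding the endpoints of an edge brings in each other edge with probability at most $p$.

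\section{Conclusions}\label{sec.conclusion}

We have determined, up to a constant factor, the size of spectral sparsifiers that tolerate $f$ adversarial vertex and edge faults. The argument averages over random induced subgraphs to place all fault sets in one ellipsoid. Its two error terms, $\sqrt p$ and $fp$, account exactly for the two terms of the lower bound.

Some questions remain. The nearly linear-time algorithm retains a factor $\log n$ in the term $n/\eps^2$. For oblivious faults, we do not know the optimal size when $1/\eps\ll f\ll\log n/\eps^2$. Our analysis also needs a bound on the total number of faults, so it does not cover the bounded-degree fault model of Bodwin et al.\ (2024).

Finally, Theorem~\ref{thm.envelope} uses the linear structure of quadratic forms. An analogue for hypergraph cuts or for $\ell_1$ losses would be a natural next step.

\section*{References}
\begin{description}
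\item Anderson, W. N. and Duffin, R. J. (1969). Series and parallel addition of matrices. {\it Journal of Mathematical Analysis and Applications}, 26(3), 576-594.
\item Assadi, S. and Shah, V. (2023). Tight bounds for vertex connectivity in dynamic streams. {\it Symposium on Simplicity in Algorithms}.
\item Batson, J., Spielman, D. A., and Srivastava, N. (2012). Twice-Ramanujan sparsifiers. {\it SIAM Journal on Computing}, 41(6), 1704-1721.
\item Bencz\'ur, A. A. and Karger, D. R. (1996). Approximating $s$-$t$ minimum cuts in $\tilde O(n^2)$ time. {\it ACM Symposium on Theory of Computing}, 47-55.
\item Bodwin, G., Haeupler, B., and Parter, M. (2024). Fault-tolerant spanners against bounded-degree edge failures: Linearly more faults, almost for free. {\it ACM-SIAM Symposium on Discrete Algorithms}.
\item Bodwin, G. and Patel, S. (2019). A trivial yet optimal solution to vertex fault tolerant spanners. {\it ACM Symposium on Principles of Distributed Computing}.
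\item Chechik, S., Langberg, M., Peleg, D., and Roditty, L. (2010). Fault tolerant spanners for general graphs. {\it SIAM Journal on Computing}, 39(7), 3403-3423.
\item Cohen, M. B., Lee, Y. T., Musco, C., Musco, C., Peng, R., and Sidford, A. (2015). Uniform sampling for matrix approximation. {\it Innovations in Theoretical Computer Science}.
\item Dinitz, M. and Krauthgamer, R. (2011). Fault-tolerant spanners: Better and simpler. {\it ACM Symposium on Principles of Distributed Computing}.
\item In, C. W., Li, Y., Woodruff, D. P., and Wu, X. (2025). Robust sparsification via sensitivity. {\it International Conference on Machine Learning}, 26446-26463.
\item Jadbabaie, A., Saberi, A., and Sra, S. (2026). Kadison--Singer partitions and Bilu--Linial graph signings in polynomial time. {\it arXiv:2609.23855}.
\item Kyng, R., Luh, K., and Song, Z. (2020). Four deviations suffice for rank 1 matrices. {\it Advances in Mathematics}, 375, 107366.
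\item Marcus, A. W., Spielman, D. A., and Srivastava, N. (2015). Interlacing families II: Mixed characteristic polynomials and the Kadison--Singer problem. {\it Annals of Mathematics}, 182(1), 327-350.
\item Nagamochi, H. and Ibaraki, T. (1992). A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph. {\it Algorithmica}, 7, 583-596.
\item Oko, K., Sakaue, S., and Tanigawa, S. (2022). Nearly tight spectral sparsification of directed hypergraphs by a simple iterative sampling algorithm. {\it arXiv:2204.02537}.
\item Petruschka, A., Sapir, S., and Tzalik, E. (2024). Color fault-tolerant spanners. {\it Innovations in Theoretical Computer Science}.
\item Prabhu, M., Schwiegelshohn, C., and Shyam, S. (2026). Fault tolerant coresets. {\it arXiv:2611.17574}.
\item Reis, V. and Rothvoss, T. (2020). Linear size sparsifier and the geometry of the operator norm ball. {\it ACM-SIAM Symposium on Discrete Algorithms}.
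\item Spielman, D. A. and Srivastava, N. (2011). Graph sparsification by effective resistances. {\it SIAM Journal on Computing}, 40(6), 1913-1926.
\item Spielman, D. A. and Teng, S.-H. (2011). Spectral sparsification of graphs. {\it SIAM Journal on Computing}, 40(4), 981-1025.
\item Tropp, J. A. (2012). User-friendly tail bounds for sums of random matrices. {\it Foundations of Computational Mathematics}, 12(4), 389-434.
\item Zhu, C. J., Storandt, S., Lam, K.-Y., Han, S., and Bi, J. (2019). Improved dynamic graph learning through fault-tolerant sparsification. {\it International Conference on Machine Learning}, 7624-7633.
\end{description}

\clearpage
\appendix
\section*{Appendix}

\subsection*{Cited results and elementary facts}

For finitely many vectors $v_e\in\real^k$, put $\nu=\|\sum_e\|v_e\|^2v_ev_e^\top\|$. We use the following results.
\begin{enumerate}[label=(R\arabic*)]
\item There are signs with $\|\sum_ex_ev_ev_e^\top\|\le4\sqrt\nu$ (Kyng et al., 2020, sharpening Marcus et al., 2015).
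\item For rational vectors, signs with $\|\sum_ex_ev_ev_e^\top\|\le3.37\sqrt\nu$ can be found in deterministic polynomial time (Jadbabaie et al., 2026, Theorem~1.1).
\item For independent uniform signs, $\Pr(\|\sum_ex_ev_ev_e^\top\|\ge t)\le2k\exp\{-t^2/(2\nu)\}$ (Tropp, 2012).
\item In a graph with $m$ edges, at most $n$ vertices and weight ratios polynomial in $n$, all effective resistances of edges can be approximated within any fixed relative error in time $O(m\,{\rm polylog}\,n)$. The failure probability can be made at most $n^{-c}$ for any fixed $c$ (Spielman and Srivastava, 2011).
\end{enumerate}
The existence results use only (R1), and (R2) is needed only for part~1 of Theorem~\ref{thm.time}.

The definition of $\Pi_W$ gives three further facts.
\begin{enumerate}[label=(P\arabic*)]
\item $\Pi_W(e,g)=0$ unless $e,g\subseteq W$. Moreover, $\sum_g\Pi_W(e,g)^2=\Pi_W(e,e)$, and $\|\Pi_Wy\|^2\le\sum_{g\subseteq W}y_g^2$ for all $y\in\real^E$.
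\item If every term contained in $W$ survives, then $(\Pi_W\phi)_e=\phi_e$ for all terms $e\subseteq W$.
\item $\Pi_{U\cup e}$ is a function of $U\setminus e$, and hence is independent of $U\cap e$.
\end{enumerate}
We write $\tau_e=\Pi_{U\cup e}(e,e)$, so that $\ell_e=\Ex\tau_e$.

\subsection*{Proof of Lemma~\ref{lem.total}}

By (P1) and (P3), $\Ex\,\Pi_U(e,e)=\Ex[\ind\{e\subseteq U\}\tau_e]=p^r\ell_e$. Hence $\sum_e\ell_e=p^{-r}\,\Ex\,\tr\Pi_U$. For matrices, $r=1$ and $\tr\Pi_U\le d$. For graphs, $r=2$ and $\tr\Pi_U\le|U|$, whose expectation is $pd$. Both cases give the bound $d/p$. \qed

\subsection*{Proof of Theorem~\ref{thm.envelope}}

Let $\Hs$ be the finite-dimensional space of real functions $h(U,g)$ of $U\subseteq V$ and $g\in E$, with inner product $\langle h,h'\rangle=\Ex\sum_gh(U,g)h'(U,g)$.

\medskip\noindent
{\bf Step 1: vectors that do not depend on the faults.}
For $e\in E'$, put $c_e=(1-p)^{-r}(1-\ell_e)^{-1}$ and
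\begin{equation}\label{eq.a}
a_e(U,g)=c_e\,\ind\{U\cap e=\emptyset\}\,\ind\{g\ne e\}\,p^{|g\cap U|/2}\,\Pi_{U\cup e}(e,g).
\end{equation}
If $a_e(U,g)\ne0$, then $g\subseteq U\cup e$ and $g\ne e$. Since $|g|=|e|$, it follows that $g\cap U\ne\emptyset$. By (P1), $\sum_{g\ne e}\Pi_{U\cup e}(e,g)^2=\tau_e(1-\tau_e)$. Using (P3), the concavity of $t(1-t)$, and $\ell_e\le1/2$, we obtain
\begin{equation}\label{eq.anorm}
\|a_e\|^2\le c_e^2\,p\,(1-p)^r\,\ell_e(1-\ell_e)=\frac{p\,\ell_e}{(1-p)^r(1-\ell_e)}\le2p.
\end{equation}

\medskip\noindent
{\bf Step 2: the vector $\bm\psi$.}
Fix $F$ and $z$. Let $X\subseteq V$ be the union of $F\cap V$ and of all terms in $F\cap E$. Then $|X|\le2f$. Define
\[
\xi(U,g)=\ind\{U\cap X=\emptyset\}\,\ind\{g\cap U\ne\emptyset\}\,p^{-|g\cap U|/2}\,\phi_g,
\qquad\psi_e=\langle a_e,\xi\rangle.
\]
For each term $g$,
\[
\Ex\big[\ind\{g\cap U\ne\emptyset\}\,p^{-|g\cap U|}\big]=\sum_{j=1}^r\binom rj(1-p)^{r-j}\le3,
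\]
so $\|\xi\|^2\le3Q$. The powers of $p$ cancel in the product $a_e\xi$. Let $\mathcal A_e$ be the event $U\cap(X\setminus e)=\emptyset$, which depends only on $U\setminus e$. Taking out the independent event $U\cap e=\emptyset$ gives
\begin{equation}\label{eq.psi}
\psi_e=\frac1{1-\ell_e}\,\Ex\Big[\ind_{\mathcal A_e}\sum_{g\ne e}\Pi_{U\cup e}(e,g)\,\phi_g\Big].
\end{equation}

\medskip\noindent
{\bf Step 3: surviving terms.}
Let $e\in E'$ survive. On $\mathcal A_e$ we have $(U\cup e)\cap X\subseteq e$, and we claim that every term $g\subseteq U\cup e$ survives. A failed element of $V$ in $g$ would lie in $X$, and hence in $e$. If $g\in F$, then $g\subseteq X$, so $g\subseteq e$ and $g=e$. Either case contradicts the survival of $e$.

By (P2), the sum in (\ref{eq.psi}) therefore equals $(1-\tau_e)\phi_e$ on $\mathcal A_e$. Thus $\psi_e=\kappa_e\phi_e$, where
\[
\kappa_e=\frac{\Ex[\ind_{\mathcal A_e}(1-\tau_e)]}{1-\ell_e},
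\qquad
0\le1-\kappa_e\le\frac{\Pr(\mathcal A_e^c)}{1-\ell_e}\le2|X|p\le4fp.
\]
This proves (b).

\medskip\noindent
{\bf Step 4: failed terms.}
Let $e\in E'$ fail. Then $\phi_e=0$, so the sum in (\ref{eq.psi}) equals $(\Pi_{U\cup e}\phi)_e$. Jensen's inequality gives
\begin{equation}\label{eq.dead}
\psi_e^2\le4\,\Ex\,(\Pi_{U\cup e}\phi)_e^2.
\end{equation}
Suppose first that $e\in F$. Each term $g\ne e$ lies in $U\cup e$ with probability at most $p$. By (P1), the expectation in (\ref{eq.dead}) is at most $pQ$.

Next let $u\in F\cap V$. For a term $e\ni u$, the event $e\setminus\{u\}\subseteq U$ has probability $p^{r-1}$. It is independent of $\Pi_{U\cup e}$, and on this event $U\cup e=U\cup\{u\}$. Therefore
\begin{align*}
\sum_{e\ni u}\Ex\,(\Pi_{U\cup e}\phi)_e^2
&=p^{1-r}\,\Ex\sum_{e\ni u}\ind\big\{e\setminus\{u\}\subseteq U\big\}\,(\Pi_{U\cup\{u\}}\phi)_e^2\\
&\le p^{1-r}\,\Ex\,\|\Pi_{U\cup\{u\}}\phi\|^2
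\ \le\ p^{1-r}\sum_{g\not\ni u}p^r\phi_g^2\ =\ pQ.
\end{align*}
The last inequality uses (P1) and the fact that $\phi$ vanishes on all terms containing $u$. Hence the terms destroyed by any one fault contribute at most $4pQ$ to $\sum_e\psi_e^2$. Summing over $F$ proves (c).

\medskip\noindent
{\bf Step 5: the envelope.}
Define $A:\Hs\to\real^{E'}$ by $(Ah)_e=\langle a_e,h\rangle$, and put
\[
K=AA^*,\qquad N=K(I+K)^{-1}=A(I+A^*A)^{-1}A^*.
\]
The matrix $N$ is the parallel sum of $K$ and $I$ (Anderson and Duffin, 1969), and it does not depend on $F$ or $z$. It satisfies $0\preceq N\preceq I$ and $N\preceq K$, so $N_{ee}\le\|a_e\|^2\le2p$ by (\ref{eq.anorm}). From (b) and (c) we have $\|\psi\|^2\le(1+4fp)Q\le2Q$. Since $\psi=A\xi$, the Cauchy--Schwarz inequality gives, for every $y\in\real^{E'}$,
\begin{align*}
(y^\top\psi)^2=\langle A^*y,\xi\rangle^2
&\le\big\langle A^*y,(I+A^*A)^{-1}A^*y\big\rangle\,\big\langle\xi,(I+A^*A)\xi\big\rangle\\
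&=(y^\top Ny)\,(\|\xi\|^2+\|\psi\|^2)\ \le\ 5Q\,y^\top Ny.
\end{align*}
This proves (a). \qed

\subsection*{Proof of Corollary~\ref{cor.halving}}

Fix $F$ and $z$. By (a), $\psi\psi^\top\preceq5QR^\top R$, so $\psi=R^\top h$ for some $h$ with $\|h\|^2\le5Q$. Then $\psi_e=v_e^\top h$, and $|\sum_{e\in E'}x_e\psi_e^2|\le5\sigma Q$. By (b), $1-\kappa_e^2\le8fp$, and together with (c) this gives $\sum_{e\in E'}|\psi_e^2-\phi_e^2|\le12fpQ$. Consequently,
\[
\Big|\sum_{e\in E}s_e\phi_e^2-Q\Big|=\Big|\sum_{e\in E'}x_e\phi_e^2\Big|\le(5\sigma+12fp)Q.
\]
For $R=N^{1/2}$, we have $\|v_e\|^2=N_{ee}\le2p$ and $\sum_ev_ev_e^\top=N\preceq I$. Hence $\nu\le2p$, and (R1) supplies the signs. \qed

\subsection*{Proof of Theorem~\ref{thm.upper}}

Run the algorithm with exact sampled leverages, the balanced rule, and $M=Cd(f/\eps+1/\eps^2)$. The output of a round is again a weighted graph or a matrix, because doubling a term replaces $b_e$ by $\sqrt2\,b_e$. In later rounds, faults on terms that have already been deleted are ignored.

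Consider round $t$, with $m_t>M$ terms. For large $C$, (\ref{eq.p}) gives $p\le1/8$ and $fp\le1/8$. For any estimates accurate within $1/8$,
\[
\{e:\ell_e\le1/8\}\subseteq E'\subseteq\{e:\ell_e\le1/2\}.
\]
By Lemma~\ref{lem.total} and (\ref{eq.p}), at most $8d/p\le m_t/2$ terms lie outside $E'$. Thus Step~1 does not fail, and $m_{t+1}\le3m_t/4$. Reversing all signs leaves $\sigma$ unchanged. By Corollary~\ref{cor.halving}, the round produces an $(f,\eps_t)$-sparsifier of its input, with
\[
\eps_t\le40\sqrt p+12fp=O\big(\sqrt{d/m_t}+fd/m_t\big).
\]
The numbers $m_t$ decrease geometrically and exceed $M$ in every executed round. Hence, for large $C$,
\begin{equation}\label{eq.sum}
\sum_t\eps_t=O\big(\sqrt{d/M}+fd/M\big)\le\eps/2.
\end{equation}
For each $F$ and $z$, the final quadratic form lies between $\prod_t(1-\eps_t)\ge1-\eps$ and $\prod_t(1+\eps_t)\le e^{\eps/2}\le1+\eps$ times the original one. At most $M$ terms remain, and each has been multiplied by a power of two. \qed

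\subsection*{Proof of Theorem~\ref{thm.lower}}

{\bf Part 1.} We may assume $f\le n-2$, since tolerating more faults is a stronger requirement and the claimed bound is already of order $n$ at $f=n-2$. Fix a vertex $v$ of degree $k$ in the sparsifier $H$. Taking $F=\emptyset$ and $z=\ind_v$ shows that its weighted degree $D$ lies in $(1\pm\eps)(n-1)$.

Suppose $f\ge1$. We must have $k>f$, because otherwise at most $f$ faults would isolate $v$ in $H$ but not in $K_n$. Delete the $f$ heaviest edges of $H$ at $v$, or their other endpoints. (Prabhu et al., 2026, use the same kind of deletion for coresets.) Testing $z=\ind_v$ gives
\[
(1-\eps)(n-1-f)\le(1-f/k)D\le(1-f/k)(1+\eps)(n-1).
\]
Thus $f/k\le2\eps+f/(n-1)$, which implies $k\ge\frac12\min\{f/(2\eps),\,n-1\}$.

The remaining term is the known lower bound without faults (see Batson et al., 2012), for which we include a short argument. Since $\|L_H-L_{K_n}\|\le\eps n$, column $v$ of this difference gives $\sum_u(s_{uv}-1)^2\le\eps^2n^2$, where $u$ ranges over the $k$ neighbors of $v$ in $H$. If $k\le(n-1)/4$, then $\sum_u(s_{uv}-1)=D-k\ge(n-1)/4\ge n/8$. The Cauchy--Schwarz inequality then gives $k\ge1/(64\eps^2)$. The two bounds on $k$ prove part~1.

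\medskip\noindent
{\bf Part 2.} Put $h=\lfloor n/2\rfloor$ and $s=\lfloor h/k\rfloor\ge16$, and note that $k\ge2f$. Take $h$ left vertices and $k$ disjoint blocks of $s$ right vertices. A word in $\{1,\ldots,s\}^k$ specifies a neighborhood with one vertex in each block. At most $2^ks^{k/2}$ words are at Hamming distance less than $k/2$ from a given word. Greedy selection therefore gives at least $(s/4)^{k/2}\ge s^{k/4}$ words with pairwise distances at least $k/2\ge f$.

Assign one of these words to each left vertex. This gives at least $s^{hk/4}$ graphs, any two of which differ at some left vertex $v$. Delete $f$ vertices that are adjacent to $v$ in the first graph but not in the second. The degrees of $v$ become $k-f$ and $k$. Since $2\eps k\le f$, we have $(1+\eps)(k-f)<(1-\eps)k$, so the two graphs need different encodings. The number of bits is thus $\Omega(hk\log s)=\Omega(nk\log(n/k))$. \qed

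\subsection*{Proof of Theorem~\ref{thm.time}}

Let $m_0$ be the number of input terms. There are $O(\log m_0)$ rounds, so it suffices that each round fail with probability at most $m_0^{-3}$.

\medskip\noindent
{\bf Part 1.} Given $U$, the entries of $\Pi_{U\cup e}$ can be computed to any inverse-polynomial precision in polynomial time. Since $0\le\tau_e\le1$, Hoeffding's inequality shows that polynomially many samples of $U$ estimate every $\ell_e$ to inverse-polynomial accuracy. This implements Step~1 and also estimates $c_e$ for $e\in E'$. By (\ref{eq.a}),
\[
K_{ee'}=c_ec_{e'}\,\Ex\Big[\ind\{U\cap(e\cup e')=\emptyset\}\sum_{g\ne e,e'}p^{|g\cap U|}\,\Pi_{U\cup e}(e,g)\,\Pi_{U\cup e'}(e',g)\Big].
\]
The expression in brackets has absolute value at most $1$, by (P1) and the Cauchy--Schwarz inequality. Also $c_e\le4$ and $p\ge1/m$. Polynomially many samples therefore give a symmetric rational estimate of $K$ with entrywise error at most $p/(2m)$. Adding $(p/2)I$ produces a matrix $\widetilde K$ with $K\preceq\widetilde K\preceq K+pI$.

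Put $\widetilde N=\widetilde K(I+\widetilde K)^{-1}$. The function $t/(1+t)$ is operator monotone, so $N\preceq\widetilde N\preceq I$. Moreover, $\widetilde N_{ee}\le\widetilde K_{ee}\le3p$. Rounding $(\widetilde N+(p/2)I)^{1/2}$ gives a rational matrix $R$ with $\widetilde N\preceq R^\top R\preceq\widetilde N+pI$. Its columns satisfy $\nu\le4p(1+p)$, so (R2) finds signs with $\sigma\le8\sqrt p$. The proof of Theorem~\ref{thm.upper} now applies.

\medskip\noindent
{\bf Part 2.} Assign the vertices independently and uniformly to classes $V_i$, $i\in\mathbb Z_q$. For an edge $e$ whose endpoints lie in different classes $V_i$ and $V_j$, put $W_e=V_i\cup V_j$. If both lie in $V_i$, put $W_e=V_i\cup V_{i+1}$. Given the classes of the endpoints, every other vertex belongs to $W_e$ independently with probability $2/q=p$. Hence $\Pi_{W_e}(e,e)$ has the distribution of $\tau_e$.

Apply (R4) to the connected components of all the graphs $G[V_i\cup V_j]$, with relative error $1/16$. Weight ratios remain polynomially bounded, because there are $O(\log n)$ rounds. These graphs have at most $nq\le m$ vertices in total. An edge occurs in one of them if its endpoints have different classes, and in $q-1$ of them otherwise, which happens with probability $1/q$. The expected total number of edges is thus at most $2m$. Averaging over $O(\log n)$ independent partitions implements Step~1, by Hoeffding's inequality, in expected time $O(m\,{\rm polylog}\,n)$.

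Take $R=N^{1/2}$ in Corollary~\ref{cor.halving}. Then $\nu\le2p$ and the dimension is at most $n^2$, so (R3) gives $\sigma=O(\sqrt{p\log n})$ with the required probability. On this one event, the round has error $O(\sqrt{p\log n}+fp)$ for all fault sets. As in (\ref{eq.sum}), the total error is $O(\sqrt{n\log n/M}+fn/M)\le\eps/2$. \qed

\subsection*{Proof of Theorem~\ref{thm.oblivious}}

The new value of $M$ still ensures $p\le1/8$ and $fp\le1/8$. Fix $F$, and condition on the current graph and on a correct outcome of Step~1. For a surviving $e\in E'$, Theorem~\ref{thm.envelope} gives $\kappa_e\ge1/2$ and $\psi_e^2\le5QN_{ee}\le10pQ$. Hence $\phi_e^2\le40pQ$ for every $z$.

Let $L$ be the Laplacian of the current graph after $F$ is deleted, and put $v_e=(L^{+})^{1/2}b_e$ for the surviving $e\in E'$. The preceding inequality says that $\|v_e\|^2\le40p$. Also $\sum_ev_ev_e^\top\preceq I$. By (R3), the relative error of the round for this $F$ is $O(\sqrt{p\log n})$, except with probability $m_0^{-3}$. The total error is $O(\sqrt{n\log n/M})\le\eps/2$. \qed

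\subsection*{Proof of Theorem~\ref{thm.color}}

For the lower bound, take $f+1$ copies of the incidence matrix of $K_d$, each in its own color. After the other $f$ colors are deleted, the rows kept from one copy must form a $(0,\eps)$-sparsifier of $K_d$. By Theorem~\ref{thm.lower}, each copy needs $\Omega(d/\eps^2)$ rows.

For the upper bound, it suffices to find a halving step on at least half of the $m$ rows with error $O(\sqrt{fd/m})$. The iteration in the proof of Theorem~\ref{thm.upper}, with $M=Cfd/\eps^2$, then completes the argument.

Write $c(e)$ for the color of row $e$, and let $\mathcal C$ be the set of colors. For $W\subseteq\mathcal C$, define $\Pi_W$ as before from the rows whose colors lie in $W$. Put $p=1/(2f)$, let $U\subseteq\mathcal C$ contain each color independently with probability $p$, and define $\Hs$ using this $U$. Abbreviate $U_e=U\cup\{c(e)\}$ and $\ell_e=\Ex\,\Pi_{U_e}(e,e)$. As in Lemma~\ref{lem.total}, $\sum_e\ell_e\le d/p=2fd$. Hence the set $E'$ of rows with $\ell_e\le\delta:=4fd/m$ contains at least $m/2$ rows. For $e\in E'$, define
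\begin{align*}
a_e(U,g)&=\ind\{c(e)\notin U\}\,\ind\{c(g)=c(e)\}\,\Pi_{U_e}(e,g),\\
a'_e(U,g)&=\ind\{c(e)\notin U\}\,\ind\{c(g)\in U\}\,\Pi_{U_e}(e,g),\\
v_e&=\big(a_e,\ a'_e,\ \ind_{c(e)}\otimes a'_e\big)\in\Hs\oplus\Hs\oplus(\real^{\mathcal C}\otimes\Hs).
\end{align*}
Then $\|a_e\|^2+\|a'_e\|^2\le\ell_e$, so $\|v_e\|^2\le2\delta$. Apply (R1) to the vectors $S^{-1/2}v_e$, where $S=I+\sum_{e\in E'}v_ev_e^*$. We obtain signs such that, for every $\theta$,
\begin{equation}\label{eq.ridge}
\Big|\sum_{e\in E'}x_e\langle v_e,\theta\rangle^2\Big|\le4\sqrt{2\delta}\,\Big(\|\theta\|^2+\sum_{e\in E'}\langle v_e,\theta\rangle^2\Big).
\end{equation}

Now fix $z$ and a set $F$ of at most $f$ colors, and define $\phi$ and $Q$ by (\ref{eq.phi}). Put
\[
\xi(U,g)=\ind\{U\cap F=\emptyset\}\,\phi_g,\qquad\xi'(U,g)=\ind\{c(g)\in U\}\,\xi(U,g),
\]
and let $\theta_1=(\xi,\xi',0)$ and $\theta_2=(0,0,\ind_F\otimes\xi')$. Since $\|\xi\|^2\le Q$ and $\|\xi'\|^2\le pQ$, we have $\|\theta_1\|^2\le3Q/2$ and $\|\theta_2\|^2\le Q/2$. Moreover,
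\[
\psi_e:=\langle v_e,\theta_1\rangle=\Ex\big[\ind\{U\cap(F\cup\{c(e)\})=\emptyset\}\,(\Pi_{U_e}\phi)_e\big].
\]
If $e$ survives, then (P2) gives $\psi_e=\kappa\phi_e$ with $\kappa=(1-p)^{|F|+1}\ge1/4$, and $\langle v_e,\theta_2\rangle=0$. If $e$ fails, then $\langle a_e,\xi\rangle=0$, so $\langle v_e,\theta_2\rangle=\psi_e$. For each color $c\in F$, Jensen's inequality and (P1) give
\[
\sum_{e\in E':\,c(e)=c}\psi_e^2\le\Ex\,\|\Pi_{U\cup\{c\}}\phi\|^2\le pQ.
\]
It follows that $\sum_e\langle v_e,\theta_2\rangle^2\le Q/2$ and $\sum_e\langle v_e,\theta_1\rangle^2\le3Q/2$. Finally,
\[
\kappa^2\sum_{e\in E'}x_e\phi_e^2=\sum_{e\in E'}x_e\langle v_e,\theta_1\rangle^2-\sum_{e\in E'}x_e\langle v_e,\theta_2\rangle^2.
\]
Two applications of (\ref{eq.ridge}) yield $|\sum_{e\in E'}x_e\phi_e^2|\le256\sqrt{2\delta}\,Q=O(\sqrt{fd/m})\,Q$, as required. \qed

\end{document}
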